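\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Multiparameter martingale inequalities]{The best constant in Burkholder's $L^p$ estimate for multiparameter martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the best constant in the $L^p$ estimate for differentially subordinate $d$-parameter martingales is $(p^*-1)^d$. The result covers all two-parameter filtrations satisfying (F4) and all product filtrations with any number of parameters. In particular, it gives the unconditional constant of the tensor Haar basis of $L^p([0,1)^d)$. The proof uses a pair of special functions to build weights which can be iterated without loss.
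\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,\F,\mathbb{P})$ be a probability space and let $d$ be a positive integer. We order $\N^d=\{0,1,2,\ldots\}^d$ coordinatewise, write $m<n$ when $m\leq n$ and $m\neq n$, and fix a nondecreasing family $(\F_n)_{n\in\N^d}$ of sub-$\sigma$-algebras of $\F$. Consider two martingales $f=(f_n)_{n\in\N^d}$, $g=(g_n)_{n\in\N^d}$ with values in a separable Hilbert space $(\bH,|\cdot|,\langle\cdot,\cdot\rangle)$; a complex space will be regarded as a real one. Their differences are defined by
$$ f_n=\sum_{m\leq n}df_m,\qquad g_n=\sum_{m\leq n}dg_m,\qquad n\in\N^d.$$
The martingale $g$ is called differentially subordinate to $f$ if, with probability $1$,
\begin{equation}\label{sub}
|dg_n|\leq |df_n|\qquad\mbox{for all }n\in\N^d.
\end{equation}
The basic example comes from the Haar system $(\chi_k)_{k\geq 0}$ on $[0,1)$, with $\chi_0=1$. Put $\chi_n=\chi_{n_1}\otimes\cdots\otimes\chi_{n_d}$ and take $df_n=c_n\chi_n$, $dg_n=\e_nc_n\chi_n$, where $c_n\in\bH$ and the scalars $\e_n$ satisfy $|\e_n|\leq 1$.

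We write $\|f\|_{L^p}=\sup_n\|f_n\|_{L^p}$, $p'=p/(p-1)$ and $p^*=\max\{p,p'\}$. In one parameter the comparison of moments was settled by Burkholder \cite{B1,B2}.

\begin{theorem}\label{burk}
Let $d=1$ and $1<p<\infty$. Then \eqref{sub} implies
$$ \|g\|_{L^p}\leq (p^*-1)\|f\|_{L^p}.$$
The constant cannot be lowered, even for finite Haar sums with $c_n\in\R$ and $\e_n=\pm1$.
\end{theorem}

For $d\geq 2$ one has to assume something about the filtration. The standard hypothesis is the condition (F4) of Cairoli and Walsh \cite{CW}:
\begin{equation}\label{F4}
\E\big(\E(\,\cdot\,|\F_n)\,\big|\,\F_m\big)=\E(\,\cdot\,|\F_{m\wedge n}),\qquad m,\,n\in\N^d.
\end{equation}
Under \eqref{F4} the $L^p$ estimate holds with some finite constant; for $d=2$ this goes back to the square function inequalities of M\'etraux \cite{Me}. Tensor powers of Burkholder's examples show that the constant is at least $(p^*-1)^d$. If the multipliers have the product form $\e_n=\e^1_{n_1}\cdots\e^d_{n_d}$, then $d$ applications of Theorem \ref{burk} give the matching upper bound. A general array of signs has no such structure.

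The usual remedy is to pass to square functions in $d-1$ directions and to use Theorem \ref{burk}, for vector-valued martingales, in the remaining one. With the square function inequalities of \cite{B2} this gives the constant $(p^*-1)^{2d-1}$. For the Haar system and $p\geq 3$ one can use instead Wang's sharp inequalities for conditionally symmetric martingales \cite{W}. The resulting bound is asymptotic to $(4/\pi)^{d-1}p^d$ as $p\to\infty$. For $p=4$ and $d=2$ it equals $3(\sqrt2+\sqrt3)=9.43\ldots$, against the lower bound $9$. Optimal \emph{orders} in $p$ for multiparameter square functions and singular integrals can be found in the works of Pipher \cite{P}, Fefferman and Pipher \cite{FP} and, recently, Li, Liang, Wick and Wu \cite{LLWW}. As far as we know, the optimal \emph{constant} under \eqref{sub} has not been determined for any $d\geq 2$ and $p\neq 2$, even for the Haar system.

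We will show that the lower bound is the true value. Let us call the filtration \emph{admissible} if for each $n\neq 0$ and each bounded $\F_n$-measurable random variable $Z$,
\begin{equation}\label{adm}
\E\big(Z\,\big|\,\sigma(\F_m:m\not\geq n)\big)=\E(Z|\F_{n-}),\qquad\mbox{where }\F_{n-}=\sigma(\F_m:m<n).
\end{equation}
This is no restriction for $d=1$, and it is equivalent to \eqref{F4} for $d=2$. For every $d$ it implies \eqref{F4}, and it holds for products of $d$ arbitrary filtrations and for filtrations generated by arrays of independent random variables. These facts are checked in Remark \ref{rem_adm}.

\begin{theorem}\label{main}
Let $1<p<\infty$ and let $f$, $g$ be $\bH$-valued martingales with respect to an admissible $d$-parameter filtration. If $g$ is differentially subordinate to $f$, then
\begin{equation}\label{mainin}
\|g\|_{L^p}\leq (p^*-1)^d\|f\|_{L^p}.
\end{equation}
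The constant is optimal for all $p$ and $d$.
\end{theorem}

\begin{corollary}\label{haar}
For $1<p<\infty$, the unconditional constant of the tensor Haar basis $(\chi_n)_{n\in\N^d}$ of the real or complex space $L^p([0,1)^d)$ equals $(p^*-1)^d$.
\end{corollary}

For $d\geq 3$ we do not know whether \eqref{F4} alone suffices for \eqref{mainin}.

We will deduce Theorem \ref{main} from the following bilinear estimate, in which the two martingales are unrelated.

\begin{theorem}\label{dual}
Let $1<p<\infty$ and let $f$, $h$ be $\bH$-valued martingales with respect to an admissible $d$-parameter filtration. Then we have the sharp bound
\begin{equation}\label{dualin}
\E\sum_{n\in\N^d}|df_n||dh_n|\leq (p^*-1)^d\|f\|_{L^p}\|h\|_{L^{p'}}.
\end{equation}
\end{theorem}

The bilinear route to Burkholder's inequality is due to Nazarov and Treil \cite{NT}. For $d=1$ the sharp constant was obtained in this way by Ba\~nuelos and Os\k{e}kowski \cite{BO1} and, with a special function of only two variables, by Ba\~nuelos, Ga\l\k{a}zka and Os\k{e}kowski \cite{BGO}. As in the latter paper, we control $|df||dh|$ by two quadratic terms $\tau|df|^2$ and $\tau^{-1}|dh|^2$ with reciprocal weights. In \cite{BGO} the weight is read off from the Hessian and depends on the current position of both martingales. Here it is produced from $|h|$ alone, by a nonlinear operation which preserves order and does not increase the norm. These two properties let us apply the operation in one direction after another.

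Some further ingredients have predecessors. Negative powers of a running maximum appear as weights in Garsia's treatment of square functions \cite{G}. Our operation is a variant of the Rubio de Francia algorithm \cite{RdF}, which was used in the multiparameter setting in \cite{FP}. The usual algorithm loses a constant factor, which we cannot afford. Martikainen \cite{Ma}, using a convexity argument from \cite{BO2}, has recently iterated over the coordinates a square function estimate whose weights are negative powers of dyadic averages. Finally, reducing differential subordination to transforms by means of additional randomness goes back, in one parameter, to \cite{B1}.

In Section 2 we show that \eqref{dualin} follows from the existence of two special functions, and we give an application to spectral multipliers. Section 3 exhibits the functions and completes the proofs. Section 4, which is informal and is not used elsewhere, explains how the formulas can be guessed.

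\section{On the method}

Fix $p>2$ and $K>0$, and put $q=p'\in(1,2)$. Assume that a continuous function $\Phi:[0,\infty)^2\to[0,\infty)$ and a $C^2$ function $b:(0,\infty)^2\to\R$ satisfy the following conditions.

\begin{itemize}
\item[1$^\circ$] (Initial condition) $b(y,r)\geq r^{q-2}$ for all $y,\,r>0$.

\item[2$^\circ$] (Majorization) If $u,\,r>0$ and $\Phi(u,r)\leq pr$, then
\begin{equation}\label{maj}
b(\Phi(u,r),r)\leq K^2u^{q-2}.
\end{equation}

\item[3$^\circ$] (Monotonicity) The derivative of $b$ in the second variable satisfies $b_r(pr,r)\geq 0$ for $r>0$. The function $\Phi$ is nondecreasing in each variable, $\Phi(u,0)>0$ for $u>0$, and for some $\kappa\in(0,1)$,
\begin{equation}\label{mean}
\Phi(u,r)^q\leq (1-\kappa)u^q+\kappa r^q,\qquad u,\,r\geq 0.
\end{equation}

\item[4$^\circ$] (Convexity) For each $r>0$ the function $(x,y)\mapsto |x|^2\big(b(y,r)-r^{q-2}\big)$ is convex on $\bH\times(0,\infty)$.
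\end{itemize}

We will prove that \eqref{dualin} then holds with the constant $K^d$. The first two lemmas concern continuous time, and in both of them $\bH$ is finite-dimensional. A filtration $(\G_t)_{0\leq t\leq T}$ will be called \emph{continuous} if it satisfies the usual conditions, $\G_T$ is the whole $\sigma$-algebra of the underlying space, and every martingale has a continuous version. We write $\E_t=\E(\,\cdot\,|\G_t)$. A \emph{weight} is a positive random variable which is bounded and bounded away from zero.

\begin{lemma}\label{weights}
Let $(\G_t)_{0\leq t\leq T}$ be a continuous filtration. To each weight $u$ one can assign an adapted, continuous, nondecreasing process $(r_t(u))_{0\leq t\leq T}$, consisting of weights, so that the following holds.
\begin{itemize}
\item[(i)] $\|r_T(u)\|_{L^q}\leq\|u\|_{L^q}$.
\item[(ii)] If $u\leq v$, then $r_t(u)\leq r_t(v)$ for all $t$.
\item[(iii)] Let $\mathcal{A}$ be a $\sigma$-algebra containing the null sets, such that $\E(\,\cdot\,|\mathcal{A})$ commutes with every $\E_t$. If $u$ is $\mathcal{A}$-measurable, then so is every $r_t(u)$.
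\item[(iv)] For every bounded $\bH$-valued martingale $X$,
\begin{equation}\label{weighted}
\E\left[r_0(u)^{q-2}|X_0|^2+\int_{0+}^T r_t(u)^{q-2}\,\mathrm{d}[X,X]_t\right]\leq K^2\,\E\, u^{q-2}|X_T|^2.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Put $R^{(0)}=0$ and
$$ R^{(j+1)}=\frac1p\sup_{t\leq T}\E_t\Phi(u,R^{(j)}),\qquad j=0,\,1,\,2,\,\ldots.$$
By 3$^\circ$ and induction, this sequence is nondecreasing and bounded by $\|u\|_{L^\infty}$. Doob's maximal inequality in $L^q$ has the constant $p$, so \eqref{mean} gives
$$ \|R^{(j+1)}\|_{L^q}^q\leq\|\Phi(u,R^{(j)})\|_{L^q}^q\leq(1-\kappa)\|u\|_{L^q}^q+\kappa\|R^{(j)}\|_{L^q}^q.$$
Hence $\|R^{(j)}\|_{L^q}\leq\|u\|_{L^q}$ for all $j$, and the same is true for $R=\lim_jR^{(j)}$. Define
$$ Y_t=\E_t\Phi(u,R),\qquad r_t=r_t(u)=\frac1p\sup_{s\leq t}Y_s.$$
Since $\Phi(u,R^{(j)})\to\Phi(u,R)$ in $L^q$, Doob's inequality shows that $r_T=R$. This yields (i). If $u\geq c>0$, then $Y\geq\Phi(c,0)>0$, so the pair $(Y,r)$ stays in a compact subset of $(0,\infty)^2$. Each step of the construction preserves order, which gives (ii). Under the assumptions of (iii), each step also preserves $\mathcal{A}$-measurability, because the suprema can be taken over countable sets of times.

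To prove (iv), let $B(x,y,r)=|x|^2b(y,r)$. By It\^o's formula,
$$ B(X_T,Y_T,r_T)=I_0+I_1+I_2+I_3,$$
where, with all derivatives evaluated at $(X_t,Y_t,r_t)$,
\begin{align*}
I_0&=B(X_0,Y_0,r_0), & I_1&=\int_{0+}^T B_x\cdot\mathrm{d}X_t+\int_{0+}^TB_y\,\mathrm{d}Y_t,\\
I_2&=\int_{0+}^TB_r\,\mathrm{d}r_t, & I_3&=\frac12\int_{0+}^TD^2_{x,y}B\;\mathrm{d}[(X,Y),(X,Y)]_t.
\end{align*}
Condition 1$^\circ$ gives $I_0\geq r_0^{q-2}|X_0|^2$. The integrands and the martingales in $I_1$ are bounded, so $\E I_1=0$. The measure $\mathrm{d}r_t$ is carried by the set $\{t:Y_t=pr_t\}$, and hence $I_2\geq 0$ by 3$^\circ$. By 4$^\circ$, the Hessian of $B-r^{q-2}|x|^2$ in $(x,y)$ is nonnegative definite, so $I_3\geq\int_{0+}^Tr_t^{q-2}\mathrm{d}[X,X]_t$. Finally, we have $\Phi(u,r_T)=Y_T\leq pr_T$, and therefore 2$^\circ$ implies $B(X_T,Y_T,r_T)\leq K^2u^{q-2}|X_T|^2$. It remains to take expectations.
\end{proof}

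\begin{remark}\label{riemann}
Let $0=t_0<t_1<\ldots<t_\ell=T$ be a partition. Put $t_{-1}=0$, $\Delta_0=\E_0$ and $\Delta_a=\E_{t_a}-\E_{t_{a-1}}$ for $1\leq a\leq\ell$. For $a\geq1$ we have
$$\E\,r_{t_{a-1}}(u)^{q-2}|\Delta_aX_T|^2=\E\,r_{t_{a-1}}(u)^{q-2}\big([X,X]_{t_a}-[X,X]_{t_{a-1}}\big).$$
The process $r(u)^{q-2}$ is continuous and bounded, so we may use dominated convergence. We find that for a given weight $u$, a bounded $\bH$-valued variable $x$ and $\e>0$, every sufficiently fine partition satisfies
\begin{equation}\label{discrete}
\sum_{a=0}^\ell\E\,r_{t_{a-1}}(u)^{q-2}|\Delta_ax|^2\leq K^2\,\E\,u^{q-2}|x|^2+\e.
\end{equation}
\end{remark}

Now let $T$ be a positive integer and let $(\G^i_t)_{0\leq t\leq T}$, $i=1,\ldots,d$, be continuous filtrations on one probability space. Assume that they \emph{commute}, that is, $\E^i_s\E^l_t=\E^l_t\E^i_s$ for all $i,\,l,\,s,\,t$. A \emph{grid} consists of $d$ partitions $0=t^i_0<\ldots<t^i_{\ell_i}=T$. Define $t^i_{-1}$ and $\Delta^i_a$ as in Remark \ref{riemann}, and put
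$$ \Delta_\nu=\Delta^1_{\nu_1}\cdots\Delta^d_{\nu_d},\qquad 0\leq\nu\leq\ell=(\ell_1,\ldots,\ell_d).$$
A random variable is \emph{$\nu$-predictable} if, for each $i$, it is measurable with respect to $\G^i_t$ with $t=t^i_{\nu_i-1}$. For the integer grid, given by $t^i_a=a$ for $0\leq a\leq T$, we denote the difference operators by $\overline\Delta{}^i_a$ and $\overline\Delta_k$.

\begin{lemma}\label{transform}
For each $k\in\{0,\ldots,T\}^d$, let $A_k$ be a random linear contraction of $\bH$ which is $k$-predictable for the integer grid. Then for all bounded $\bH$-valued random variables $F$, $H$,
\begin{equation}\label{transformin}
\sum_k\E\big\langle A_k\overline\Delta_kF,\overline\Delta_kH\big\rangle\leq K^d\|F\|_{L^p}\|H\|_{L^q}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. The weights and the estimate for $H$.} Fix $\e>0$ and put $u=|H|+\e$. Let $r^i$ be the operation of Lemma \ref{weights} for the $i$-th filtration. We choose the partitions and the weights one direction at a time. Start with $\rho_\emptyset=u$ and $S_0=\E\,u^{q-2}|H|^2\leq\|u\|_{L^q}^q$. At the $i$-th stage put
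\begin{align*}
\rho_{\nu_1,\ldots,\nu_i}&=r^i_t(\rho_{\nu_1,\ldots,\nu_{i-1}})\qquad\mbox{with }t=t^i_{\nu_i-1},\\
S_i&=\sum_{\nu_1,\ldots,\nu_i}\E\,\rho_{\nu_1,\ldots,\nu_i}^{q-2}\,\big|\Delta^1_{\nu_1}\cdots\Delta^i_{\nu_i}H\big|^2.
\end{align*}
The sum $S_{i-1}$ has finitely many terms, and \eqref{discrete} applies to each of them. So we can choose the $i$-th partition, containing all the integers of $[0,T]$, so fine that $S_i\leq K^2S_{i-1}+\e$. After $d$ stages we have a grid and weights $\rho_\nu$ with
\begin{equation}\label{forH}
\sum_\nu\E\,\rho_\nu^{q-2}|\Delta_\nu H|^2\leq K^{2d}\|u\|_{L^q}^q+\e\sum_{i=0}^{d-1}K^{2i}.
\end{equation}

We record three properties of these weights. First, $\|\rho_\nu\|_{L^q}\leq\|u\|_{L^q}$, by (i). Second, $\rho_\nu$ is nondecreasing in each $\nu_i$. Indeed, this holds at the $i$-th stage because $r^i_t$ is nondecreasing in $t$, and by (ii) it survives the later stages. Third, $\rho_\nu$ is $\nu$-predictable. Indeed, the required measurability in the direction $i$ holds at the $i$-th stage because $r^i$ is adapted, and by (iii) it survives the later stages.

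\smallskip

\emph{Step 2. The estimate for $F$.} Consider one direction, with the notation of Remark \ref{riemann}. Let $w_0\leq\ldots\leq w_\ell$ be weights such that $w_a$ is $\G_{t_{a-1}}$-measurable, and let $x$ be bounded. For $a\geq 1$,
\begin{align*}
\E\,w_a|\E_{t_a}x|^2&=\E\,w_a|\E_{t_{a-1}}x|^2+\E\,w_a|\Delta_ax|^2\\
&\geq\E\,w_{a-1}|\E_{t_{a-1}}x|^2+\E\,w_a|\Delta_ax|^2.
\end{align*}
Summing over $a$, we get $\sum_{a=0}^\ell\E\,w_a|\Delta_ax|^2\leq\E\,w_\ell|x|^2$. By the second and third properties above, this can be applied to the weights $\rho_\nu^{2-q}$ in the directions $d,\,d-1,\,\ldots,\,1$ in turn. Since $(2-q)(p/2)'=q$, H\"older's inequality and the first property give
\begin{equation}\label{forF}
\sum_\nu\E\,\rho_\nu^{2-q}|\Delta_\nu F|^2\leq\E\,\rho_{\ell_1,\ldots,\ell_d}^{2-q}|F|^2\leq\|u\|_{L^q}^{2-q}\|F\|_{L^p}^2.
\end{equation}

\smallskip

\emph{Step 3. Conclusion.} Let $k(\nu)$ be the multi-index with coordinates $\lceil t^i_{\nu_i}\rceil$, so that $\overline\Delta_k=\sum_{k(\nu)=k}\Delta_\nu$. Suppose that $k(\nu)=k(\nu')=k$ and $\nu_i\neq\nu_i'$ for some $i$. Then $k_i\geq1$ and $A_k$ is $\G^i_{k_i-1}$-measurable. Thus $A_k$ commutes with the mutually orthogonal projections $\Delta^i_{\nu_i}$ and $\Delta^i_{\nu_i'}$, and $\E\langle A_k\Delta_\nu F,\Delta_{\nu'}H\rangle=0$. Consequently, the left-hand side of \eqref{transformin} equals
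$$ \sum_\nu\E\langle A_{k(\nu)}\Delta_\nu F,\Delta_\nu H\rangle\leq\bigg(\sum_\nu\E\,\rho_\nu^{2-q}|\Delta_\nu F|^2\bigg)^{1/2}\bigg(\sum_\nu\E\,\rho_\nu^{q-2}|\Delta_\nu H|^2\bigg)^{1/2}.$$
We insert \eqref{forH} and \eqref{forF} and let $\e\to0$.
\end{proof}

To return to discrete time, we need to represent martingales by means of independent random variables. Results of this type are due to Montgomery-Smith \cite{MS} for $d=1$ and to Rzeszut and Trojan \cite{RT} for atomic (F4) filtrations with $d=2$. We include a proof of the version that we use. Fix $N\geq1$ and put $I=\{0,\ldots,N\}^d$, $\bN=(N,\ldots,N)$. Let $\xi=(\xi_m)_{m\in I}$ be independent variables, uniform on $[0,1]$, and let $\F_n'=\sigma(\xi_m:m\leq n)$.

\begin{lemma}\label{repr}
Let $(\F_n)$ be admissible and let $V$ be a bounded $\F_\bN$-measurable variable with values in a Euclidean space. Then there is a bounded Borel function $V'$ of $\xi$ such that $(\E(V'|\F'_n))_{n\in I}$ and $(\E(V|\F_n))_{n\in I}$ have the same law.
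\end{lemma}

\begin{proof}
First we find a nondecreasing family of countably generated $\sigma$-algebras $\mathcal{B}_n\subseteq\F_n$, $n\in I$, such that $V$ is $\mathcal{B}_\bN$-measurable and, for every bounded $\mathcal{B}_\bN$-measurable $Z$,
\begin{equation}\label{stable}
\E(Z|\F_n)=\E(Z|\mathcal{B}_n),\qquad \E(Z|\F_{n-})=\E(Z|\mathcal{B}_{n-})\quad(\mbox{the latter for }n\neq0).
\end{equation}
Start with $\sigma(V)$ at $n=\bN$ and trivial $\sigma$-algebras elsewhere. Given such a family, take a countable algebra generating its largest member. Enlarge the family, keeping it nondecreasing, so that the conditional expectations of the indicators of these sets, given $\F_n$ and $\F_{n-}$, become measurable as \eqref{stable} requires. Countably many new sets suffice, since every $\F_{n-}$-measurable variable is measurable with respect to countably many sets from $\bigcup_{m<n}\F_m$. Repeat this countably many times and let $\mathcal{B}_n$ be generated by all the stages. Then \eqref{stable} follows by approximation in $L^1$.

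Write $\mathcal{B}_n=\sigma(Z_n)$ with real $Z_n$, and order $I$ lexicographically. Every predecessor $m$ of $n$ satisfies $m\not\geq n$, and every $m<n$ is a predecessor. By \eqref{adm} and \eqref{stable}, the conditional law of $Z_n$ given all the preceding variables depends only on $(Z_m)_{m<n}$. Let $\psi_n$ be the corresponding conditional quantile function and define recursively
$$ Z'_n=\psi_n\big((Z'_m)_{m<n},\xi_n\big).$$
Then $(Z'_n)_{n\in I}$ has the same law as $(Z_n)_{n\in I}$, and $Z'_n$ is $\F'_n$-measurable. Write $V=v(Z_\bN)$ with $v$ bounded and Borel, and put $V'=v(Z'_\bN)$. For each $n$, the recursion expresses $V'$ as a function of $(Z'_m)_{m\leq n}$ and $(\xi_m)_{m\not\leq n}$. The latter family is independent of $\F_n'$, so $\E(V'|\F'_n)=\E(V'|Z'_m,\,m\leq n)$. On the other hand, $\E(V|\F_n)=\E(V|Z_m,\,m\leq n)$ by \eqref{stable}. The claim follows.
\end{proof}

\begin{remark}\label{rem_adm}
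(a) Admissibility implies \eqref{F4}. Indeed, take $m,\,n\in I$ and apply the lemma to a bounded $\F_n$-measurable $V$. Then $V'=\E(V'|\F'_n)$, so $\E(V'|\F'_m)=\E(V'|\F'_{m\wedge n})$ by independence. The equality of laws transfers this identity to $V$.

(b) For $d=2$ the converse holds. Assume \eqref{F4} and let $\E^i_a$ be the conditional expectation with respect to $\F^i_a=\sigma(\F_m:m_i\leq a)$. By martingale convergence, $\E^1_a\E^2_c=\E^2_c\E^1_a=\E(\,\cdot\,|\F_{(a,c)})$. For $n=(a,c)$ we have $\sigma(\F_m:m\not\geq n)=\F^1_{a-1}\vee\F^2_{c-1}$. If $U_1$, $U_2$ are bounded and measurable with respect to $\F^1_{a-1}$ and $\F^2_{c-1}$, respectively, then
$$ \E(U_1U_2|\F_n)=\E^2_c\big(U_1\,\E(U_2|\F_{(a,c-1)})\big)=\E(U_1|\F_{(a-1,c)})\,\E(U_2|\F_{(a,c-1)}),$$
which is $\F_{n-}$-measurable. (If $a=0$ or $c=0$, the corresponding factor is absent.) Thus $\F_n$ and $\sigma(\F_m:m\not\geq n)$ are conditionally independent given $\F_{n-}$, and this is \eqref{adm}.

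(c) Let $\F_n=\F^1_{n_1}\vee\ldots\vee\F^d_{n_d}$, where the $d$ filtrations are independent. If $n$ has at least two nonzero coordinates, then $\F_{n-}=\F_n$ and \eqref{adm} is trivial. If it has exactly one, \eqref{adm} follows from independence. Similarly, let $\F_n=\sigma(\mathcal{A}_m:m\leq n)$ with independent $\sigma$-algebras $\mathcal{A}_m$. Then \eqref{adm} holds because $\F_n=\F_{n-}\vee\mathcal{A}_n$ and $\mathcal{A}_n$ is independent of $\sigma(\F_m:m\not\geq n)$.
\end{remark}

We can now connect the special functions with the bilinear estimate.

\begin{theorem}\label{method}
If $\Phi$ and $b$ satisfy 1$^\circ$--4$^\circ$, then \eqref{dualin} holds with $K^d$ in place of $(p^*-1)^d$.
\end{theorem}

\begin{proof}
It suffices to bound the sum over $n\in I$, assuming that the norms of $f$ and $h$ are finite. This sum is a continuous function of $(f_\bN,h_\bN)\in L^p\times L^q$, so we may take $f_\bN$, $h_\bN$ bounded and $\bH$ finite-dimensional. By Lemma \ref{repr}, applied to $V=(f_\bN,h_\bN)$, we may also assume that the filtration is $(\F_n')_{n\in I}$. Then $f_\bN=f(\xi)$ and $h_\bN=h(\xi)$, where the letters $f$, $h$ now denote bounded Borel functions on $[0,1]^I$.

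For such a function $\varphi$, let $P^i_a\varphi$ be obtained by integrating out all the coordinates $m$ with $m_i>a$. Put $P^i_{-1}=0$, $D^i_a=P^i_a-P^i_{a-1}$ and $D_n=D^1_{n_1}\cdots D^d_{n_d}$. Then $df_n=D_nf(\xi)$, $dh_n=D_nh(\xi)$, and these functions depend only on the coordinates $m\leq n$.

A contraction which aligns $df_n$ with $dh_n$ need not be predictable, so Lemma \ref{transform} does not apply directly. To overcome this, we first reveal a candidate for the next layer of $\xi$, and only then toss a coin to decide whether the candidate is accepted.

\smallskip

\emph{Step 1. Candidates and coins.} Fix $\delta\in(0,1)$ and an integer $L\geq2$. Let
$$ \Lambda=\{(0,1)\}\cup\big(\{1,\ldots,N\}\times\{1,\ldots,L\}\big),\qquad T=2NL.$$
Put $s(0,1)=0$ and $s(a,j)=2\big((a-1)L+j\big)$ for $a\geq1$.

Let $W$ be a Gaussian white noise on $[-1,T]^d$, and work with the completed $\sigma$-algebra that it generates. For $0\leq t\leq T$, let $\G^i_t$ be generated by the null sets and by the restriction of $W$ to $\{z:z_i\leq t\}$. These $d$ filtrations commute, since the restrictions of $W$ to disjoint sets are independent. Each of them is generated by its initial $\sigma$-algebra and a sequence of independent Brownian motions, independent of that $\sigma$-algebra. By the martingale representation theorem, they are continuous.

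For $k\in\{0,\ldots,T\}^d$ let $W_k$ be the noise of the cube $\prod_i(k_i-1,k_i]$. We use these variables to build two families.
\begin{itemize}
\item For all multi-indices $m$, $j$ with $(m_i,j_i)\in\Lambda$ for each $i$, let $\xi_{m,j}$ be a function of $W_k$ which is uniform on $[0,1]$. Here $k_i=\max\{s(m_i,j_i)-1,0\}$.
\item For $1\leq i\leq d$, $1\leq a\leq N$ and $1\leq j<L$, let the coin $\eta^i_{a,j}\in\{0,1\}$ be a function of $W_k$ with mean $\delta$. Here $k_i=s(a,j)$ and the other coordinates of $k$ vanish. Put $\eta^i_{a,L}=1$.
\end{itemize}
Different variables use different cubes, so all of them are independent. Note that the coins of the direction $i$ are $\G^l_0$-measurable for $l\neq i$.

A \emph{selector} is an array $\sigma=(\sigma^i_a)_{1\leq i\leq d,\,0\leq a\leq N}$ with $(a,\sigma^i_a)\in\Lambda$. It determines a point $\xi[\sigma]\in[0,1]^I$ by
$$ \xi[\sigma]_m=\xi_{m,(\sigma^1_{m_1},\ldots,\sigma^d_{m_d})}.$$
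If $\sigma$ is a function of the coins, then $\xi[\sigma]$ has the law of $\xi$ and is independent of the coins. Define the selector $J$ by $J^i_0=1$ and $J^i_a=\min\{j:\eta^i_{a,j}=1\}$ for $a\geq1$, and put
$$ F=f(\xi[J]),\qquad H=h(\xi[J]).$$

\smallskip

\emph{Step 2. The differences of $F$ and $H$.} Set
$$ \zeta^i_{0,1}=1,\qquad \zeta^i_{a,j}=1_{\{J^i_a\geq j\}}(\eta^i_{a,j}-\delta)\quad\mbox{for }a\geq1,\ j<L.$$
Fix $i$ and $(a,j)\in\Lambda$ with $j<L$. Let $\sigma$ be a selector whose $i$-th row is $J^i$ and whose other rows are functions of the coins of the other directions. Let $\sigma'$ be obtained from $\sigma$ by replacing $\sigma^i_a$ with $j$. We claim that for every bounded Borel $\varphi$,
\begin{equation}\label{onediff}
\overline\Delta{}^i_{s(a,j)}\,\varphi(\xi[\sigma])=\zeta^i_{a,j}\,D^i_a\varphi(\xi[\sigma']).
\end{equation}
The other rows of $\sigma$ are $\G^i_0$-measurable and take finitely many values, so we may treat them as constant. For $c\geq1$, the layer $(\xi[\sigma]_m)_{m_i=c}$ is then the $J^i_c$-th of $L$ independent, identically distributed candidates. The filtration $\G^i$ reveals the $l$-th candidate at time $s(c,l)-1$ and the coin $\eta^i_{c,l}$ at time $s(c,l)$. The layer $c=0$ is known at time $0$ and the others are independent of $\G^i_0$. This proves \eqref{onediff} for $a=0$.

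Let $a\geq1$ and $s=s(a,j)$. The event $\{J^i_a\geq j\}$ belongs to $\G^i_{s-1}$. Outside it, the conditional expectations of $\varphi(\xi[\sigma])$ at times $s-1$ and $s$ are both equal to $P^i_a\varphi(\xi[\sigma])$. On this event,
$$ \E^i_s\,\varphi(\xi[\sigma])=\eta^i_{a,j}\,P^i_a\varphi(\xi[\sigma'])+(1-\eta^i_{a,j})\,P^i_{a-1}\varphi(\xi[\sigma']),$$
because for $\eta^i_{a,j}=0$ the $a$-th layer is one of the candidates not yet revealed. At time $s-1$ we have the same formula with $\delta$ in place of $\eta^i_{a,j}$. Subtracting, we obtain \eqref{onediff}.

Now take multi-indices $n$, $j$ with $(n_i,j_i)\in\Lambda$ and $j_i<L$ for all $i$. Let $k=k(n,j)$ have the coordinates $s(n_i,j_i)$, and let $J^{n,j}$ be obtained from $J$ by replacing each $J^i_{n_i}$ with $j_i$. We apply \eqref{onediff} for $i=1,\ldots,d$ in turn. The factors $\zeta$ which have already appeared are $\G^i_0$-measurable, so they pass through the next difference operator. With $\zeta_{n,j}=\prod_i\zeta^i_{n_i,j_i}$, we get
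\begin{equation}\label{alldiff}
\overline\Delta_kF=\zeta_{n,j}\,D_nf(\xi[J^{n,j}]),\qquad\overline\Delta_kH=\zeta_{n,j}\,D_nh(\xi[J^{n,j}]).
\end{equation}

\smallskip

\emph{Step 3. The use of Lemma \ref{transform}.} The vectors $\alpha=D_nf(\xi[J^{n,j}])$ and $\beta=D_nh(\xi[J^{n,j}])$ are $k$-predictable. To see this, fix $i$ and recall that they depend only on the coordinates $m\leq n$. The rows of $J^{n,j}$ other than the $i$-th are $\G^i_0$-measurable, and so are all $\xi_{m,j'}$ with $m_i=0$. This settles the case $n_i=0$. If $n_i\geq1$, then the indices $J^i_c$ with $c<n_i$ and the variables $\xi_{m,j'}$ with $m_i<n_i$ or $(m_i,j'_i)=(n_i,j_i)$ are all $\G^i_{k_i-1}$-measurable. Nothing else enters $\alpha$ and $\beta$.

The map $(n,j)\mapsto k(n,j)$ is injective. For $k=k(n,j)$ define
$$ A_kx=\frac{\langle x,\alpha\rangle\,\beta}{|\alpha||\beta|},$$
with $A_k=0$ if $|\alpha||\beta|=0$. Put $A_k=0$ for all the other $k$. By \eqref{alldiff} and the independence noted in Step 1,
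$$ \E\big\langle A_k\overline\Delta_kF,\overline\Delta_kH\big\rangle=\E\,\zeta_{n,j}^2|\alpha||\beta|=\E|df_n||dh_n|\cdot\prod_{i=1}^d\E(\zeta^i_{n_i,j_i})^2.$$
We have $\E(\zeta^i_{0,1})^2=1$ and, for $a\geq1$,
$$ \sum_{j=1}^{L-1}\E(\zeta^i_{a,j})^2=\sum_{j=1}^{L-1}\delta(1-\delta)^j=(1-\delta)-(1-\delta)^L=:\gamma<1.$$
So Lemma \ref{transform} yields
$$ \gamma^d\sum_{n\in I}\E|df_n||dh_n|\leq K^d\|F\|_{L^p}\|H\|_{L^q}=K^d\|f_\bN\|_{L^p}\|h_\bN\|_{L^q}.$$
Letting $L\to\infty$ and then $\delta\to0$ finishes the proof.
\end{proof}

\textbf{An application.} Theorem \ref{main}, whose proof is completed in the next section, gives the best constant in the multivariate form of Stein's theorem on multipliers of Laplace transform type. See \cite{S} for $d=1$ and \cite{Wr} for multivariate spectral multipliers.

For $i=1,\ldots,d$, let $\cL_i$ be a nonnegative self-adjoint operator on the $L^2$ space of a standard probability space. Assume that the operators $e^{-t\cL_i}$ preserve positivity and constants, and let $\cL=(\cL_1,\ldots,\cL_d)$ act on the product space. For a bounded measurable $a:(0,\infty)^d\to\mathbb{C}$, set
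$$ M_a(\lambda)=\lambda_1\cdots\lambda_d\int_{(0,\infty)^d}a(t)e^{-\langle t,\lambda\rangle}\mathrm{d}t,$$
with $M_a(\lambda)=0$ if some $\lambda_i$ vanishes. We claim that for $1<p<\infty$,
\begin{equation}\label{multiplier}
\|M_a(\cL)\|_{L^p\to L^p}\leq(p^*-1)^d\|a\|_{L^\infty},
\end{equation}
and that no smaller constant works for all such $\cL$ and $a$.

We use Rota's dilation \cite{Ro}. Fix $\delta>0$ and let $(Z^i_l)_{l\geq0}$ be independent stationary Markov chains with the transition operators $e^{-\delta\cL_i/2}$. Put $Z_0=(Z_0^1,\ldots,Z_0^d)$. For bounded $\varphi$, the formula
$$ f_n=\E\big(\varphi(Z_0)\,\big|\,Z^i_l:\ l\geq N-n_i,\ 1\leq i\leq d\big),\qquad n\in I,$$
defines a martingale with respect to a product filtration. By reversibility and the Markov property, for $k\in\{0,\ldots,N-1\}^d$ we have
$$ \E(df_{\bN-k}|Z_0)=\prod_{i=1}^d\big(e^{-k_i\delta\cL_i}-e^{-(k_i+1)\delta\cL_i}\big)\varphi(Z_0).$$
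Suppose that $a$ equals $a_k$ on the cube $\delta(k+[0,1)^d)$ for these $k$, and vanishes elsewhere. Then $M_a(\cL)\varphi(Z_0)=\E(\sum_ka_kdf_{\bN-k}|Z_0)$, and \eqref{multiplier} follows from \eqref{mainin}. A general $a$ is an almost everywhere limit of such step functions, bounded by $\|a\|_{L^\infty}$. The multipliers then converge pointwise and boundedly, so the spectral theorem and Fatou's lemma give \eqref{multiplier}.

For the sharpness it is enough, by taking tensor powers, to treat $d=1$. Let $\cL\chi_k=\lambda_k\chi_k$, where $\lambda_0=0$, $\lambda_k=R^k$ for $k\geq1$, and $R>1$. The operator
$$ e^{-t\cL}=\sum_{k\geq0}\big(e^{-t\lambda_k}-e^{-t\lambda_{k+1}}\big)\E(\,\cdot\,|\chi_0,\ldots,\chi_k)$$
preserves positivity and constants. Let $a=\e_k$ on $[R^{-k-1/2},R^{-k+1/2})$ for $k\geq1$, and $a=0$ elsewhere. Then $M_a(\lambda_k)\to\e_k$ as $R\to\infty$, for each $k\geq1$. It remains to note that the examples of Theorem \ref{burk} can be taken with $c_0=0$: place a rescaled copy of a Haar sum on $[0,1/2)$ and its negative on $[1/2,1)$.

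\section{The special functions}

Let $p>2$ and $q=p'$ as before. Define
\begin{equation}\label{functions}
\Phi(u,r)=\left(\frac{u^q}{q}+\frac{r^q}{p}\right)^{1/q},\qquad b(y,r)=r^{q-2}+p(p-2)\frac{r^{q-1}}{y}.
\end{equation}
We will repeatedly use the identities
$$ q-1=\frac{1}{p-1}=\frac qp,\qquad 2-q=(p-2)(q-1),\qquad\frac{2-q}{q}=\frac{p-2}{p}.$$
The majorization depends on an elementary estimate, which we prove first.

\begin{lemma}\label{endpoint}
We have $qp^q-q+1\leq(p-1)^{p/(p-2)}$.
\end{lemma}

\begin{proof}
Put $x=q-1\in(0,1)$, so that $p=(1+x)/x$ and $p/(p-2)=(1+x)/(1-x)$. After multiplication by $x^{1+x}$, the claim becomes
$$ (1+x)^{2+x}-x^{2+x}\leq x^{-x(1+x)/(1-x)}.$$
Since $\log(1/x)\geq2(1-x)/(1+x)$, the right-hand side is at least $e^{2x}$. Bernoulli's inequality gives $(1+x)^x\leq1+x^2$, and clearly $x^{2+x}\geq x^3$. So the left-hand side is at most
\begin{align*}
(1+x)^2(1+x^2)-x^3&=1+2x+2x^2+x^3+x^4\\
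&\leq1+2x+2x^2+\tfrac43x^3+\tfrac23x^4\leq e^{2x}.\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{special}
The functions \eqref{functions} satisfy 1$^\circ$--4$^\circ$ with $K=p-1$.
\end{theorem}

\begin{proof}[Proof of 1$^\circ$]
This is immediate, since $p(p-2)>0$.
\end{proof}

\begin{proof}[Proof of 3$^\circ$ and 4$^\circ$]
The requirements on $\Phi$ are evident, with equality in \eqref{mean} for $\kappa=1/p$. Next,
$$ b_r(pr,r)=r^{q-3}\big[(q-2)+(p-2)(q-1)\big]=0.$$
The function in 4$^\circ$ is a positive multiple of $|x|^2/y$. The second derivative of the latter in the direction $(h,k)\in\bH\times\R$ equals $2|h-kx/y|^2/y\geq0$.
\end{proof}

\begin{proof}[Proof of 2$^\circ$]
By homogeneity we may take $r=1$. Put $y=\Phi(u,1)$. Then $p^{-1/q}<y\leq p$ and $u^q=qy^q-q+1$. Taking logarithms, we see that \eqref{maj} is equivalent to
$$ G(y):=\log\left(1+\frac{p(p-2)}{y}\right)+\frac{p-2}{p}\log\big(qy^q-q+1\big)\leq2\log(p-1).$$
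We have
\begin{align*}
G'(y)&=-\frac{p(p-2)}{y(y+p(p-2))}+\frac{(p-2)q^2y^{q-1}}{p(qy^q-q+1)}\\
&=\frac{(p-2)q^2\,\psi(y)}{py\,(y+p(p-2))(qy^q-q+1)},
\end{align*}
where
$$ \psi(y)=y^q\big(y+p(p-2)\big)-(p-1)^2(qy^q-q+1)=y^{q+1}-py^q+p-1.$$
Note that $\psi(1)=0$ and $\psi'(y)=y^{q-1}\big((q+1)y-pq\big)$. So $\psi$ decreases up to the point $pq/(q+1)=(p+q)/(q+1)>1$ and increases afterwards. Hence $\psi$ is positive on $(0,1)$, and on $(1,\infty)$ it changes sign once, from negative to positive. It follows that $G\leq\max\{G(1),G(p)\}$ on $(p^{-1/q},p]$. Now $G(1)=2\log(p-1)$, while Lemma \ref{endpoint} gives
\[ G(p)=\log(p-1)+\frac{p-2}{p}\log\big(qp^q-q+1\big)\leq2\log(p-1).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{dual} and of Corollary \ref{haar}]
By Remark \ref{rem_adm}(a), the filtration satisfies \eqref{F4}. Fix $N$, let $\E^i_a$ be the conditional expectation given $\F_{(N,\ldots,a,\ldots,N)}$, with $a$ in the $i$-th place, and let $\E^i_{-1}=0$. These operators commute, and $df_n=\prod_i(\E^i_{n_i}-\E^i_{n_i-1})f_\bN$ for $n\in I$. Thus martingale differences with distinct indices are orthogonal.

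For $p>2$, the bound \eqref{dualin} follows from Theorems \ref{method} and \ref{special}. For $p<2$ we exchange the roles of $f$ and $h$. For $p=2$ we use the Cauchy--Schwarz inequality and orthogonality.

Now let $g$ be differentially subordinate to $f$, with $\|f\|_{L^p}<\infty$. Then $g_\bN\in L^p$, and for any martingale $h$ bounded in $L^{p'}$,
$$ \E\langle g_\bN,h_\bN\rangle=\sum_{n\in I}\E\langle dg_n,dh_n\rangle\leq\sum_{n\in I}\E|df_n||dh_n|\leq(p^*-1)^d\|f\|_{L^p}\|h\|_{L^{p'}}.$$
Taking the supremum over $h$ and then over $N$, we obtain \eqref{mainin}. By Remark \ref{rem_adm}(c), this applies to the product of $d$ copies of the filtration $(\sigma(\chi_0,\ldots,\chi_k))_{k\geq0}$, which gives the upper bound in Corollary \ref{haar}.

Finally, let $0<C<p^*-1$. By Theorem \ref{burk} there are finite real sums $\varphi=\sum c_k\chi_k$ and $\tilde\varphi=\sum\e_kc_k\chi_k$, with $\e_k=\pm1$, such that $\|\tilde\varphi\|_{L^p}>C\|\varphi\|_{L^p}$. The tensor Haar coefficients of $\tilde\varphi^{\otimes d}$ and $\varphi^{\otimes d}$ agree up to sign, and $\|\tilde\varphi^{\otimes d}\|_{L^p}>C^d\|\varphi^{\otimes d}\|_{L^p}$. So the constant cannot be lowered in Corollary \ref{haar} or in \eqref{mainin}. The same holds for \eqref{dualin}, which implies \eqref{mainin} with the same constant.
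\end{proof}

\section{On the search for $b$ and $\Phi$}

We close with a heuristic derivation of the formulas \eqref{functions}.

\smallskip

\emph{Step 1. The point of equality.} A sharp result requires every estimate of Section 2 to be almost an equality for some martingales. In Doob's inequality this happens when the maximal function is close to $p$ times the terminal value, that is, when $r_T\approx Y_T=\Phi(u,r_T)$. In \eqref{mean} and in Lemma \ref{weights}(i) it is natural to expect $r_T\approx u$. So we look for homogeneous functions such that $\Phi(1,1)=1$ and \eqref{maj} is an equality at $u=r=1$. In particular, $K^2=b(1,1)$.

\smallskip

\emph{Step 2. The formula for $b$.} A function of the form $|x|^2/\omega(y)$, with $\omega>0$, is convex exactly when $\omega$ is concave. Thus 4$^\circ$ degenerates when $1/(b-r^{q-2})$ is affine in $y$. The simplest guess is that it is proportional to $y$. By homogeneity,
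$$ b(y,r)=r^{q-2}+c\,\frac{r^{q-1}}{y}$$
for some $c>0$. The condition $b_r(pr,r)\geq0$ reads $c\geq p(2-q)/(q-1)=p(p-2)$. The smallest choice gives $K^2=1+p(p-2)=(p-1)^2$, the square of Burkholder's constant.

\smallskip

\emph{Step 3. The formula for $\Phi$.} The first candidate is $\Phi(u,r)=u$, for which $r_t(u)$ would be a multiple of the running maximum of $\E_tu$. It fails, because $u^{2-q}b(u,1)$ is unbounded as $u\to0$. To find the correction, note that the two sides of \eqref{maj} must be tangent at $u=r=1$. This gives
$$ -p(p-2)\,\Phi_u(1,1)=(p-1)^2(q-2),$$
that is, $\Phi_u(1,1)=1/q$. By homogeneity $\Phi_r(1,1)=1/p$, which forces $\kappa=1/p$ in \eqref{mean}. So $\Phi$ has to depend on $r$, and this is why the weight in Lemma \ref{weights} is defined by a fixed point. Finally, $b$ decreases in $y$, so 2$^\circ$ is easiest to satisfy when $\Phi$ is as large as \eqref{mean} allows. This is the function in \eqref{functions}.

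\end{document}
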